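\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[The zeroth law for a fixed force]{On the stationary Navier-Stokes
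  equations: Resonant forcing and the zeroth law for a fixed polynomial force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider the three-dimensional Navier-Stokes equations in a toroidal shell
  with impermeable, stress-free walls. The fluid is driven by an explicit cubic
  polynomial force, which depends neither on time nor on the viscosity $\nu$.
  We prove that for every sufficiently small $\nu$ there is a smooth stationary
  solution whose velocity is bounded, and whose energy dissipation is bounded
  above and below, uniformly in $\nu$. The dissipation persists in every open
  subset of the domain. The mechanism is a resonance between the stationary
  response to the force and oscillations carried by the flow.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The zeroth law of turbulence, which underlies Kolmogorov's theory of 1941,
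asserts that a fluid stirred at large scales dissipates energy at a rate that
does not vanish with the viscosity. In its formulation for a permanent regime one
fixes a smooth, time-independent force $f$ in
\begin{align*}
  \p_t u+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \nabla\cdot u=0,
\end{align*}
takes averages $\langle\cdot\rangle$ over space and long times, and only then
lets $\nu\to0$. One expects that $U^2=\langle|u|^2\rangle$ stays bounded and that
$\nu\langle|\nabla u|^2\rangle$ stays comparable to $U^3$. This cannot hold for
all solutions, since there are laminar flows of size $\nu^{-1}$. The basic
existence problem is whether it holds for some force and some family of
solutions. The following works describe its status:
\begin{itemize}
\item Doering and Foias \cite{DF} proved the upper bound
  $\nu\langle|\nabla u|^2\rangle\le c_1U^3+c_2\nu U^2$ on $\T^3$. Flows between
  stress-free walls are treated in \cite{DES}.
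\item Constantin, Tarfulea and Vicol \cite{CTV} discuss the problem in the above
  form and prove the absence of anomalous dissipation for a two-dimensional
  model. In the periodic setting they list even the existence of bounded
  sequences of stationary solutions as open.
\item On a finite time interval Bru\`e and De Lellis \cite{BD} obtained anomalous
  dissipation along a sequence of viscosities, with forces that depend on $t$ and
  $\nu$ and are bounded in $C^\alpha$, $\alpha<1$. Their Questions 2.1 and 2.2
  ask whether either dependence can be removed. Johansson and Sorella \cite{JS}
  removed the dependence on time. Further constructions with forces of limited
  uniform regularity are given in \cite{BCCDS}, \cite{CP}, \cite{Li}.
\item The closest result known to us is due to Cheskidov \cite{Ch}. He shows that
  the Doering-Foias bound is attained by a sequence of time-periodic solutions on
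  $\T^3$, whose forces depend on $t$ and $\nu$ and converge in $C(\R;L^2)$. He
  points out that no example is known with time-independent forces, even if they
  may vary with $\nu$.
\end{itemize}

In this article we solve the existence problem in a bounded domain
$\Omega\subset\R^3$ with stress-free walls, with one polynomial force and for all
small viscosities. Our solutions are stationary. That is, they satisfy
\begin{align}
  \label{eq:NS}
  \begin{aligned}
    u\cdot\nabla u+\nabla p&=\nu\Delta u+f, & \nabla\cdot u&=0 &&\text{in }\Omega,\\
    u\cdot n&=0, & \big((\nabla u+\nabla u^T)n\big)\times n&=0 &&\text{on }\p\Omega.
  \end{aligned}
\end{align}

Our mechanism resembles an idea of Zillinger \cite{Z}. For a shear flow $U(y)$ and a
stationary forcing $f$ with zero mean along the streamlines, he splits the
solution into a stationary part $U^{-1}\p_x^{-1}f$ and a transported part. He
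observes that the interaction of the two parts is a \emph{resonant} forcing, whose
effect accumulates along trajectories, although $f$ itself is not resonant. We
arrange for two such resonances to feed each other in a flow with closed
streamlines. A transported oscillation then grows by a fixed factor on each
circuit, however short its wavelength is. Viscosity balances this growth at
wavelength $\sqrt\nu$, and an oscillation of fixed amplitude at that wavelength
dissipates energy at a fixed rate.

\subsection{Main results}

Let $X=(X_1,X_2,X_3)\in\R^3$ and let $y(X)$ be the distance from $X$ to the circle
$\{X_1^2+X_2^2=\delta^{-2},\,X_3=0\}$. We set
\begin{align*}
  \Omega=\{X:1<y(X)<1+h\},\qquad r=\delta\sqrt{X_1^2+X_2^2}.
\end{align*}
Given a function $F$, we consider the force
\begin{align}
  \label{eq:force}
  f=(F(r)-F_*)\,(-X_2,X_1,0),\qquad
  F_*=\frac{\int_\Omega r^2F(r)\,dX}{\int_\Omega r^2\,dX}.
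\end{align}
It is divergence free, tangent to $\p\Omega$ and exerts no net torque. For
$F(r)=r^2$ it is a cubic polynomial.

\begin{thm}
  \label{thm:main}
  There is $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$
  and let $F:(0,\infty)\to\R$ be real analytic and strictly increasing. Then
  there are $h_0,c,C>0$ such that, for each $0<h\le h_0$ and \emph{every}
  $0<\nu\le ch^2$, the problem \eqref{eq:NS} with the force \eqref{eq:force} has
  an axisymmetric solution $u_\nu\in C^\infty(\overline\Omega)$ which satisfies:
  \begin{enumerate}
  \item $\|u_\nu\|_{L^\infty}^2+\nu\|\nabla u_\nu\|_{L^\infty}^2\le C$.
  \item $c|\Omega|\le\nu\int_\Omega|\nabla u_\nu|^2\le C|\Omega|$.
  \item For every open set $O\subset\Omega$,
    \[\liminf_{\nu\to0}\ \nu\int_O|\nabla u_\nu|^2\ge c|O|.\]
  \end{enumerate}
\end{thm}

\begin{rem}
  We comment on the scope of the theorem.
  \begin{itemize}
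  \item The domain and the force are fixed as $\nu\to0$. A stationary solution
    equals its long-time average, so $\nu\langle|\nabla u_\nu|^2\rangle/U^3$ is
    bounded below. This is the scaling of the Doering-Foias bound.
  \item The walls do no work, and by (3) the dissipation is not a boundary layer
    effect. The bound (1) is due to the nonlinearity, since the Stokes flow driven
    by $f$ has size $\nu^{-1}$.
  \item The solutions oscillate with fixed amplitude on the scale $\sqrt\nu$.
    They do not exhibit an inertial range, and we do not claim that they are
    stable. Their angular momentum and meridional flux are not prescribed.
  \item The proof uses the axial symmetry and the boundary conditions. It does
    not cover $\T^3$ or no-slip walls.
  \end{itemize}
\end{rem}

Several other ingredients have predecessors. The growth of short waves along
trajectories is studied in \cite{FV}, \cite{LH}. Short waves of finite amplitude
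held in balance by viscosity appear in formal asymptotics for G\"ortler vortices
\cite{HL} and for internally heated convection \cite{MLBG}. Von Mises coordinates
on closed streamlines are a standard tool of Prandtl-Batchelor theory \cite{Ba},
\cite{FGLT}, and the scalar equation for the total head is classical, see
\cite{GW}. Our use of a reflection symmetry is inspired by Kirchg\"assner's
reversible spatial dynamics \cite{K}.

\subsection{Organization of the Article}

\begin{itemize}
\item Section \ref{sec:model} introduces coordinates and identifies the resonance
  in the limit $h=0$.
\item Section \ref{sec:stream} reduces \eqref{eq:NS} to a system for two scalar
  functions, with estimates that are uniform in $\nu$.
\item Section \ref{sec:NS} solves this system. The main point is to control the
  amplitude of the wave over roughly $\nu^{-1/2}$ periods, which we do by
  reflecting the solution at each crest and trough.
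\end{itemize}

\section{Model Case: An Infinitely Thin Shell}
\label{sec:model}

Let $\theta$ be the azimuthal angle and define $x\in\T=\R/2\pi\Z$ by
\begin{align*}
  r=1+\delta y\cos x,\qquad X_3=y\sin x .
\end{align*}
We assume $\delta\le\frac14$ and $h\le1$. The unit vectors $e_x,e_y,e_\theta$ form
a right-handed orthonormal frame. We also use
\begin{align*}
  \rho=1+\delta\cos x,\qquad t=x+\delta\sin x,\qquad \p_x=\rho\,\p_t .
\end{align*}
From here on $t\in\T$ denotes this angle, not time. We work with the force
\begin{align}
  \label{eq:phi}
  \varphi\,re_\theta,\qquad \varphi=\gamma(F(r)-F_*)+\tau .
\end{align}
Here $\gamma>0$ is a small constant and $\tau\in\R$ is an auxiliary unknown, which
will turn out to vanish. For $\tau=0$ this force is $\gamma\delta f$. That is
enough for Theorem \ref{thm:main}, since \eqref{eq:NS} is invariant under
$(u,p,\nu,f)\mapsto(au,a^2p,a\nu,a^2f)$, $a>0$.

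We look for an axisymmetric flow
\begin{align*}
  u=r^{-1}(\nabla\psi\times e_\theta+\Gamma e_\theta),\qquad \psi=hQs,
\end{align*}
where $Q\in[1,2]$ is a parameter and $s\in[0,1]$ labels the stream surfaces
$y=Y(x,s)$. We take $(x,s)$ as independent variables and write
\begin{align*}
  \ell=(Y^2+Y_x^2)^{1/2},\qquad \bN=Ye_y-Y_xe_x,\qquad
  \bN\cdot\nabla r=\delta(Y\cos x+Y_x\sin x).
\end{align*}
In terms of the head $H=p+|u|^2/2$, the meridional speed and the velocity are
\begin{align}
  \label{eq:u}
  q=(2H-2p-r^{-2}\Gamma^2)^{1/2},\qquad
  u=\frac q\ell(Ye_x+Y_xe_y)+\frac\Gamma re_\theta .
\end{align}
Finally, we introduce the viscous scale by
\begin{align*}
  \mu=\sqrt\nu=\eps h,\qquad Z=s/\eps,\qquad D=\p_Z=\eps\p_s ,
\end{align*}
and assume $\eps\le1$, so that $\mu\le h$.

The exact equations are stated in Section \ref{sec:stream}. If we put $h=0$ in
them, then $Y=\ell=1$, $r=\rho$, the pressure is independent of $s$, and $F_*$
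becomes $F_0=\int_\T\rho^3F(\rho)\,dx/\int_\T\rho^3\,dx$. The equations for $H$
and $\Gamma$ become
\begin{align}
  \label{eq:model}
  \begin{split}
    qH_x&=\Lambda H-\rho^{-2}\xi^2-Q^{-2}q^2(D\Gamma)^2+\varphi\Gamma,\\
    q\Gamma_x&=\Lambda\Gamma+\varphi\rho^2,
  \end{split}
\end{align}
where $\Lambda=(\rho q/Q)^2D^2+(\xi/Q)D$ and $\xi=(\rho^2DH-\Gamma D\Gamma)/Q$.

Let $\varphi_0=\gamma(F(\rho)-F_0)$. Since $\rho^3\varphi_0$ is even with mean
zero, the functions
\begin{align*}
  \Gamma_0=\frac1Q\int_0^x\rho^3\varphi_0,\qquad
  H_0=\frac1Q\int_0^x\rho\varphi_0\Gamma_0,\qquad
  p_0=H_0-\frac{Q^2+\Gamma_0^2}{2\rho^2}
\end{align*}
are periodic. They solve \eqref{eq:model} with $\tau=0$ and $q=Q/\rho$. This is the
stationary part of the flow in the sense of \cite{Z}. We write perturbations as
\begin{align}
  \label{eq:pert}
  \Gamma=\Gamma_0+g,\qquad H=H_0+b+\rho^{-2}\Gamma_0g,\qquad p=p_0+\varpi .
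\end{align}
To first order $q$ changes by $\rho(b-\varpi)/Q$. Hence the linearization of
\eqref{eq:model} is
\begin{align}
  \label{eq:lin}
  \Big(\p_x-\frac\rho QD^2\Big)\binom bg
  =M\binom{b-\varpi}{g}+\frac{\tau\rho^3}{Q}\binom01,\qquad
  M=-\begin{pmatrix}0&\Gamma_0(\rho^{-2})'\\ Q^{-2}\rho^2\Gamma_0'&0\end{pmatrix}.
\end{align}
The entries of $M$ describe the interaction of the stationary part with a
transported perturbation. They are resonant: their means along a streamline do
not vanish.

\begin{prop}
  \label{prop:model}
  If $\gamma>0$ is sufficiently small, the following holds for $Q\in[1,2]$.
  \begin{enumerate}
  \item There are $\lambda=\lambda(Q)\in(0,1]$ and a real invertible matrix
    $E(x)$, $x\in\T$, both analytic in $(x,Q)$, such that
    \[E_x=ME-\lambda\rho EJ,\qquad J=\operatorname{diag}(1,-1).\]
    The number $k(Q)=\sqrt{Q\lambda}$ satisfies $k(1)>k(2)$.
  \item If $b,g$ are independent of $s$, solve \eqref{eq:lin} with $\varpi=b$,
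    and $\int_\T b\,dx=0$, then $b=g=0$ and $\tau=0$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Define $\rho_*$ by $F(\rho_*)=F_0$. Then $\Gamma_0'$ has mean zero and has the
  sign of $\rho-\rho_*$. Therefore
  \begin{align*}
    \int_\T M_{12}\,dx&=\int_\T\Gamma_0'(\rho^{-2}-\rho_*^{-2})\,dx=-\gamma Q^{-1}m_1,\\
    \int_\T M_{21}\,dx&=-Q^{-2}\int_\T\Gamma_0'(\rho^2-\rho_*^2)\,dx=-\gamma Q^{-3}m_2,
  \end{align*}
  with $m_1,m_2>0$ independent of $\gamma$ and $Q$. The monodromy matrix of
  $\p_x-M$ equals $I+\int_\T M\,dx+O(\gamma^2)$ and has determinant one. For small
  $\gamma$ it thus has simple real eigenvalues $e^{\pm2\pi\lambda}$, where
  \[2\pi\lambda=\gamma Q^{-2}\sqrt{m_1m_2}+O(\gamma^2).\]
  This gives $k(1)>k(2)$. If $y_\pm(x)$ are the corresponding Floquet solutions,
  we take $E=(e^{-\lambda t}y_+,e^{\lambda t}y_-)$.

  In (2) the equations read $g_x=\tau\rho^3/Q$ and $b_x=M_{12}g$. By periodicity
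  $\tau=0$ and $g$ is constant. Since $M_{12}$ has nonzero mean, $g=0$. Then $b$
  is constant, hence zero.
\end{proof}

We fix such a $\gamma$. With $(b,g)^T=Ev$, equation \eqref{eq:lin} becomes
\begin{align}
  \label{eq:L0}
  L_0v:=v_t-\lambda Jv-Q^{-1}D^2v=\bc_1\varpi+\bc_2\tau ,
\end{align}
where $\bc_1(x),\bc_2(x)\in\R^2$ are analytic. We write $\be=(1,0)^T$ and call the
$t$-average of the first component of $v$ the \emph{neutral mode}. On this mode
$L_0$ acts as $-Q^{-1}(D^2+k^2)$. The solutions we construct look locally like
$\alpha\cos(kZ+\text{const})\,\be$, with $\alpha>0$ independent of $\nu$.

\section{The Equations in Streamline Coordinates}
\label{sec:stream}

We return to $h>0$. The unknowns are $Y,p,H,\Gamma$ and a function $\xi$, which
represents the scaled azimuthal vorticity. With $q$ as in \eqref{eq:u}, we consider
on $\T\times[0,1]$ the system
\begin{subequations}
  \label{eq:sys}
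  \begin{align}
    Y_s&=\frac{hQ\ell}{Yrq},\label{eq:Y}\\
    p_s&=\frac{hQ}{\ell rq}\Big(\frac{Y_x}{Y}p_x
         -\frac{q^2}{\ell^2}(YY_{xx}-Y^2-2Y_x^2)
         +\frac{\Gamma^2}{r^3}\bN\cdot\nabla r-\frac\mu r\xi_x\Big),\label{eq:p}\\
    \xi-\frac{\mu^2}{q\ell}\xi_x&=\frac{r^2DH-\Gamma D\Gamma}{Q}
         -\frac{\mu Y_x}{q\ell Yr}(r^2H_x-\Gamma\Gamma_x),\label{eq:xi}\\
    \frac q\ell H_x&=\Lambda_+H-r^{-2}\big(\xi^2+|\mu\nabla\Gamma|^2\big)
         +\varphi\Gamma,\label{eq:H}\\
    \frac q\ell\Gamma_x&=\Lambda_-\Gamma+\varphi r^2.\label{eq:G}
  \end{align}
\end{subequations}
Here
\begin{align}
  \label{eq:grad}
  \mu\nabla=\frac{rq}{Q\ell}\bN D+\frac\mu Ye_x\p_x
\end{align}
and
\begin{align*}
  \Lambda_\pm={}&\Big(\frac{rq}Q\Big)^2D^2+\frac\xi QD+\frac{\mu^2}{Y^2}\p_x^2
  -\frac{2\mu rqY_x}{Q\ell Y}D\p_x\\
  &+(1\pm1)\frac{\mu q}{Q\ell}(\bN\cdot\nabla r)D\mp\frac{\mu^2\delta\sin x}{Yr}\p_x .
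\end{align*}
At $s=0$ and $s=1$ we impose $Y=1+hs$ and
\begin{align}
  \label{eq:bc}
  D\Gamma=\frac{2\mu Q\delta\cos x}{r^2q}\,\Gamma,\qquad
  \frac{r^2DH-\Gamma D\Gamma}{Q}=\Big(1-\frac{\mu^2}{qY}\p_x\Big)\frac{2\mu rq}{Y}.
\end{align}

\begin{lem}
  \label{lem:equiv}
  Suppose that $Y,H,\Gamma\in C^2$, $p\in C^1$ and $\xi,\xi_x\in C^0$ solve
  \eqref{eq:sys} with these boundary conditions, and that $Y,r,q>0$. Then
  $\tau=0$, and \eqref{eq:u} defines a smooth solution of \eqref{eq:NS} with the
  force \eqref{eq:phi}.
\end{lem}

\begin{proof}
  By \eqref{eq:Y}, $(x,s)\mapsto(x,Y)$ is a $C^2$ diffeomorphism onto
  $\T\times[1,1+h]$ and $\nabla\psi=(rq/\ell)\bN$. Hence the meridional part of
  $u$ is $u_m=r^{-1}\nabla\psi\times e_\theta$, so $u$ is divergence free and
  tangent to $\p\Omega$. On axisymmetric functions the gradient is given by
  \eqref{eq:grad}, and $u\cdot\nabla=(q/\ell)\p_x$.

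  Let $\Delta^*=\Delta-2r^{-1}\nabla r\cdot\nabla$ and
  $\omega=r^{-1}\Delta^*\psi$. Then
  $\curl u=-\omega e_\theta+r^{-1}\nabla\Gamma\times e_\theta$ and
  \begin{align}
    \label{eq:lamb}
    u\cdot\nabla u+\nabla p=\nabla H-u\times\curl u
    =\nabla H-\frac\omega r\nabla\psi-\frac{\Gamma}{r^2}\nabla\Gamma
    +\frac{u\cdot\nabla\Gamma}{r}e_\theta .
  \end{align}
  On the other hand, $\p_xe_x=-e_y$ and $\p_xe_y=e_x$ give
  \begin{align*}
    \bN\cdot(u\cdot\nabla u)=\frac{q^2}{\ell^2}(YY_{xx}-Y^2-2Y_x^2)
    -\frac{\Gamma^2}{r^3}\bN\cdot\nabla r .
  \end{align*}
  Thus \eqref{eq:p} and \eqref{eq:xi} state that
  \begin{align}
    \label{eq:normal}
    \nabla\psi\cdot(u\cdot\nabla u+\nabla p)+\mu u\cdot\nabla\xi&=0,\\
    \notag \mu^{-1}q^2\xi-\mu u\cdot\nabla\xi
    &=\nabla\psi\cdot(\nabla H-r^{-2}\Gamma\nabla\Gamma).
  \end{align}
  Comparing with \eqref{eq:lamb}, we find $\xi=\mu r\omega$. It follows that
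  $\nu\Delta^*s=\eps\xi/Q$. Since $\Delta x=-\Delta^*x=-\delta\sin x/(Yr)$, the
  chain rule yields $\Lambda_+=\nu\Delta$ and $\Lambda_-=\nu\Delta^*$. Moreover
  $\xi\in C^1$, because it is the unique periodic solution of the linear ordinary
  differential equation \eqref{eq:xi}, whose coefficients are $C^1$.

  Consider the continuous vector field
  \[\bR=\nabla H-u\times\curl u+\nu\curl\curl u-\varphi re_\theta .\]
  We have
  $-\curl\curl u=r^{-1}(\nabla(r\omega)\times e_\theta+\Delta^*\Gamma\,e_\theta)$.
  Hence \eqref{eq:G} gives $\bR\cdot e_\theta=0$ and \eqref{eq:normal} gives
  $\bR\cdot\nabla\psi=0$. So $\bR=\chi u_m$ for a continuous function $\chi$. By
  \eqref{eq:H}, in the sense of distributions,
  \begin{align*}
    \nu\nabla\cdot\bR-u\cdot\bR
    =\nu\Delta H-\nu|\curl u|^2-u\cdot\nabla H+\varphi\Gamma=0 .
  \end{align*}
  This means $\nu\chi_x=q\ell\chi$, and periodicity forces $\chi=0$. The momentum
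  equation therefore holds.

  On the walls $Y_x=0$, and the stress-free conditions are
  $\p_y(\Gamma/r^2)=0$ and $\p_y(u\cdot e_x/y)=0$. The first is the first equation
  in \eqref{eq:bc}. The second is equivalent to $\omega=2q/Y$. By \eqref{eq:xi}
  and \eqref{eq:bc}, the periodic function $\xi-2\mu rq/Y$ is annihilated on the
  walls by $1-\mu^2(qY)^{-1}\p_x$. It therefore vanishes there, as required.

  Since $\Delta^*\psi\in C^1$ and $\psi$ is constant on each wall, $u\in W^{2,a}$
  for all $a<\infty$. Elliptic regularity for the Stokes system with stress-free
  boundary conditions (see \cite{SS}) then gives $u\in C^\infty(\overline\Omega)$.
  Finally, testing the momentum equation with the rigid rotation $re_\theta$ gives
  $\int_\Omega\varphi r^2=0$. By the definition of $F_*$ this is $\tau=0$.
\end{proof}

\subsection{Function Spaces}

For a continuous function $a=\sum_n a_n(s)e^{int}$ and a weight $w$ on $\Z$ we use
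the norm $\sum_nw(n)\sup_s|a_n(s)|$. Let $\langle n\rangle=1+|n|$ and
$K(n)=(\langle n\rangle+\mu^2n^2)^{1/2}$. We write
\begin{itemize}
\item $\|a\|_j$, and $\cA_j$ for the space, if $w=\langle n\rangle K^j$, $j=0,1,2$,
\item $\|a\|'$, and $\cA'$ for the space, if $w=\langle n\rangle K^2/(1+h|n|)$,
\item $[a]$ if $w=1$.
\end{itemize}
Each weight is nondecreasing in $|n|$ and satisfies
$1\le w\le2\langle n\rangle^3$ and $w(2n)\le8w(n)$. Hence
$w(n+n')\le8(w(n)+w(n'))$, and all these spaces are Banach algebras with an
absolute constant. Comparing weights gives, with an absolute constant $C$,
\begin{align}
  \label{eq:weights}
  \begin{gathered}
    \|a_t\|_0+\|\mu^2a_{tt}\|_0+\|\mu a_t\|_1+\|ha_t\|'+\|a\|'\le C\|a\|_2,\\
    \|\mu a_t\|_0\le\|a\|_1,\qquad \|\mu a\|_2\le C(\|a\|_1+\|\mu^2a_t\|_1).
  \end{gathered}
\end{align}
The function $\rho^2-1$ has norm at most $C\delta$ in each space, again with $C$
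absolute. The space $\cX$ for the $\R^2$-valued unknown $v$ has the norm
\[\|v\|_\cX=\|v\|_2+\|Dv\|_1+\|D^2v\|_0 .\]
A bar denotes the average over $s\in[0,1]$.

Unless called absolute, constants may depend on $\delta,F,\gamma$. They never
depend on $h$, $\eps$ or $Q$, and $h$ is assumed sufficiently small.

\begin{defi}
  Let $R$ be a map between Banach spaces, defined on a ball around $0$ whose
  radius is independent of $h,\eps,Q$. We call $R$ \emph{small} if
  $\|R(0)\|\le Ch$ and its Lipschitz constant on each smaller ball of radius $a$
  around $0$ is at most $C(h+a)$.
\end{defi}

We will use the following fact repeatedly. Let $\Phi(x,\zeta)$ be analytic near
$\T\times\{0\}$. By Cauchy's estimates its Taylor coefficients of order $j$ in
$\zeta$ have norm at most $C^{j+1}$ in each of the above algebras. Hence $\Phi$
defines an analytic map on a ball of fixed radius in each algebra, with uniform
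bounds. If $\Phi$ vanishes to second order at $\zeta=0$, this map is small. All
maps below depend continuously on $Q$.

\subsection{Reduction to Two Unknowns}

We write $Y=1+h(s+\eta)$, where $\eta=0$ at $s=0,1$, and use \eqref{eq:pert} with
$(b,g)^T=Ev$. In particular $b$ is a linear function of $v$. We measure
$W=(\eta,\varpi,\xi)$ by
\begin{align*}
  \|W\|=\|\eta_s\|_2+\|h\eta_t\|_2+\|\varpi\|_2+\|\xi\|_1+\|\mu^2\xi_t\|_1 .
\end{align*}
This controls $\eta$, $Y_x$ and $\mu\xi$ in $\cA_2$. Note that $W\mapsto Y-1$ is a
small map into $\cA_2$, and that $F_*-F_0=O(h)$.

\begin{lem}
  \label{lem:slave}
  Let $\delta$ be smaller than an absolute constant. For $v$ in a ball of fixed
  radius in $\cX$, equations \eqref{eq:Y}--\eqref{eq:xi} have a solution $W(v)$.
  It is uniformly Lipschitz in $v$ and satisfies
  \[\|W(v)\|\le C(h+\|v\|_\cX),\qquad \|\varpi_s\|_0\le Ch .\]
  The map $v\mapsto\varpi-\bar b$ is small from $\cX$ to $\cA_0$.
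\end{lem}

\begin{proof}
  With $\Pi=\rho^2\varpi/Q^2$ the three equations take the form
  \begin{align}
    \label{eq:slave}
    \begin{split}
      \eta_s-\Pi&=-Q^{-2}\rho^2b+R_1,\\
      \Pi_s+h^2\rho^2\eta_{tt}&=-Q^{-2}\rho^2h\mu\xi_t+R_2,\\
      \xi-Q^{-1}\mu^2\rho^2\xi_t&=Q^{-1}\rho^2Db+R_3 .
    \end{split}
  \end{align}
  We claim that $R_1,R_2,R_3$ are small as maps of $(v,W)$ into $\cA_2$, $\cA'$
  and $\cA_1$, respectively. Call an analytic function of $x$ and
  $\zeta=(Y-1,Y_x,\varpi,v)$ a coefficient. Then:
  \begin{itemize}
  \item $R_1$ is a coefficient which vanishes at $\zeta=0$ and whose linear part
    involves only $Y-1$.
  \item $R_2$ is the sum of $h$ times a coefficient and of the terms
    $h\p_t(h\eta_t)$, $h\varpi_t$, $h\mu\xi_t$, each multiplied by a coefficient
    vanishing at $\zeta=0$.
  \item $R_3$ is the sum of $\mu$ times a coefficient and of the terms $Dv$,
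    $\mu v_t$, $\mu^2\xi_t$, each multiplied by a coefficient vanishing at
    $\zeta=0$.
  \end{itemize}
  The claim now follows from \eqref{eq:weights}.

  Next we invert the left-hand side, first with $\rho$ replaced by $1$. The third
  equation is solved by the Fourier multiplier $(1-i\mu^2n/Q)^{-1}$. For the
  $n$-th mode of the first two, put $\kappa=h|n|$ and consider
  \[\eta'-\Pi=G_1,\qquad \Pi'-\kappa^2\eta=G_2,\qquad \eta(0)=\eta(1)=0 .\]
  The Dirichlet Green's function of $-\p_s^2+\kappa^2$ is
  \[\mathcal G(s,s')=\frac{\sinh(\kappa\min(s,s'))\sinh(\kappa(1-\max(s,s')))}
    {\kappa\sinh\kappa},\]
  understood as a limit if $\kappa=0$. Off the diagonal it satisfies
  \[|\p_s^i\p_{s'}^j\mathcal G|\le C(1+\kappa)^{i+j-1}e^{-\kappa|s-s'|},
    \qquad i,j\le1 .\]
  With these pointwise derivatives, the solution is
  \[\eta=\int_0^1(\mathcal G_{s'}G_1-\mathcal GG_2)\,ds',\qquad
    \Pi=\int_0^1(\mathcal G_{ss'}G_1-\mathcal G_sG_2)\,ds' .\]
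  Hence
  \[\sup\big(|\eta'|+\kappa|\eta|+|\Pi|\big)
    \le C\big(\sup|G_1|+(1+\kappa)^{-1}\sup|G_2|\big).\]
  Summing over $n$, we obtain
  $\|\eta_s\|_2+\|h\eta_t\|_2+\|\Pi\|_2\le C(\|G_1\|_2+\|G_2\|')$. These constants
  are absolute. For small $\delta$ a Neumann series therefore restores the factors
  $\rho^2$ on the left of \eqref{eq:slave}.

  The linear part of \eqref{eq:slave} is triangular: one solves first for $\xi$ and
  then for $(\eta,\Pi)$, using $\|h\mu\xi_t\|'\le C\|\mu\xi\|_2$. The contraction
  principle now gives $W(v)$ with the stated bound and Lipschitz dependence.

  By \eqref{eq:p} and \eqref{eq:weights}, $h^{-1}\varpi_s$ is a bounded Lipschitz
  function of $v$ with values in $\cA_0$. In particular $\varpi-\bar\varpi$ is
  small. Averaging the first equation of \eqref{eq:slave} in $s$ shows that
  $\bar\varpi-\bar b$ is small as well.
\end{proof}

The linear part of the remaining equations is
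\begin{align*}
  \cL(v,\tau)=Lv-\bc_1\bar b-\bc_2\tau,\qquad
  L=L_0-Q^{-1}\mu^2\p_t\rho^2\p_t .
\end{align*}
The second part of the next proposition expresses an approximate symmetry under
reflections in $Z$.

\begin{prop}
  \label{prop:reduce}
  There is a small map $\cN$ from $\cX\times\R$ to $\cA_0$ with the following
  properties.
  \begin{enumerate}
  \item Suppose that
    \begin{align}
      \label{eq:reduced}
      \cL(v,\tau)=\cN(v,\tau),\qquad Dv|_{s=0,1}=0 .
    \end{align}
    Then there is $\tilde v$ with $\|\tilde v-v\|_\cX\le C\mu$ such that
    $\tilde v$ and $W(\tilde v)$ satisfy the assumptions of Lemma
    \ref{lem:equiv}.
  \item For all $(v,\tau)$ in the domain of $\cN$,
    \begin{align}
      \label{eq:rev}
      \big[\cN(v,\tau)+\bc_1\bar b+\bc_2\tau-\Phi(x,\bp,v,Dv,D^2v)\big]\le C\mu .
    \end{align}
    Here $\bp(x,s)$ is a vector-valued function, depending on $(v,\tau)$, with
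    \[[\bp]\le C(h+\|v\|_\cX+|\tau|),\qquad [D\bp]\le C\mu .\]
    The function $\Phi$ is analytic, independent of $h$ and $\eps$, and even in
    the argument $Dv$. Its derivatives with respect to $(v,Dv,D^2v)$ vanish at
    $(\bp,v,Dv,D^2v)=0$.
  \end{enumerate}
\end{prop}

\begin{proof}
  We first make the boundary conditions homogeneous. For the unknown $\tilde v$,
  with $W=W(\tilde v)$, the conditions \eqref{eq:bc} read
  $D\tilde v=\mu B(\tilde v)$ at $s=0,1$. By \eqref{eq:weights}, $B$ is bounded and
  Lipschitz with values in $\cA_1$. Define
  \begin{align*}
    (\mathcal EB)_n(Z)=\frac{B_n|_{s=1}\cosh(KZ)-B_n|_{s=0}\cosh(K(\eps^{-1}-Z))}
    {K\sinh(K/\eps)} .
  \end{align*}
  Then $D\mathcal EB=B$ at $s=0,1$ and $\|\mathcal EB\|_\cX\le C\|B\|_1$. For every
  $v$ in a fixed ball, the equation $\tilde v=v+\mu\mathcal EB(\tilde v)$ has a
  solution by contraction. The difference $\tilde v-v$ has norm and Lipschitz
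  constant $O(\mu)$. If $Dv=0$ at $s=0,1$, then $\tilde v$ satisfies
  \eqref{eq:bc}.

  Now multiply \eqref{eq:H} and \eqref{eq:G} by $\ell/q$ and make the linear
  changes of variables that led to \eqref{eq:L0}. The result is
  \[L\tilde v=\bc_1\varpi+\bc_2\tau+R_4 .\]
  Put $\bp=(Y-1,Y_x,\varpi,\tau,F_*-F_0)$, and now call an analytic function of $x$
  and $(\bp,\tilde v)$ a coefficient. By the computation \eqref{eq:lin}, $R_4$ is a
  sum of terms of four types:
  \begin{enumerate}
  \item[(i)] a coefficient which vanishes at the origin and whose linear part
    involves only $Y-1$ and $F_*-F_0$;
  \item[(ii)] a coefficient vanishing at the origin, times $D^2\tilde v$,
    $\mu D\tilde v_t$ or $\mu^2\tilde v_{tt}$;
  \item[(iii)] a coefficient times a quadratic form in $(\xi,D\tilde v)$;
  \item[(iv)] $\mu$ or $\mu^2$ times a coefficient times a polynomial in
    $(\tilde v_t,D\tilde v)$.
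  \end{enumerate}
  Each is small as a map into $\cA_0$. Together with Lemma \ref{lem:slave}, this
  shows that
  \[\cN(v,\tau)=R_4+\bc_1(\varpi-\bar b)-L(\tilde v-v)\]
  is small. Here $b$ is formed from $v$, while $\varpi$ and $R_4$ are formed from
  $\tilde v$. With this definition \eqref{eq:reduced} implies \eqref{eq:sys} and
  \eqref{eq:bc}.

  For fixed $\mu$ the weight of $\cA_j$ is comparable to $\langle n\rangle^{1+j}$.
  Hence $H,\Gamma\in C^2$, $p\in C^1$, and $\xi,\xi_x,Y_{xx},Y_{xs}$ are
  continuous. By \eqref{eq:Y}, so is $Y_{ss}$. This proves (1).

  For (2), note that $v_t$, $v_{tt}$, $\tilde v_t$, $\tilde v_{tt}$,
  $D\tilde v_t$ and $\xi_t$ are bounded in the norm $[\,\cdot\,]$. Up to errors
  $O(\mu)$ in this norm we may therefore drop all terms with an explicit factor
  $\mu$, replace $\xi$ by $(r^2DH-\Gamma D\Gamma)/Q$ using \eqref{eq:xi}, and
  replace $\tilde v$ by $v$. What remains of $\bc_1\varpi+\bc_2\tau+R_4$ is
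  $\Phi$. The replacement for $\xi$ is linear in $Dv$, so $Dv$ enters $\Phi$ only
  quadratically. The assertion on the derivatives follows from (i)--(iii).
  Finally,
  \[DY=\mu(1+\eta_s),\qquad DY_x=\mu\rho\eta_{st},\qquad D\varpi=\eps\varpi_s\]
  are $O(\mu)$ in $\cA_0$ by Lemma \ref{lem:slave}.
\end{proof}

\section{The Forced Navier-Stokes Problem}
\label{sec:NS}

It remains to solve \eqref{eq:reduced}. We regard functions of $s\in[0,1]$ also as
functions of $Z\in[0,1/\eps]$.

\subsection{The Linearized Problem}

For an $\R^2$-valued function $G$, let $PG$ be its neutral mode minus the
$s$-average of that mode. Thus $PG$ is a scalar function of $s$ with mean zero.
Apart from this one scalar function, $\cL$ is uniformly invertible.

\begin{lem}
  \label{lem:linear}
  Let $\delta$ be smaller than an absolute constant. For each $G\in\cA_0$ with
  $PG=0$ there is a unique $(v,\tau)\in\cX\times\R$ such that
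  \[\cL(v,\tau)=G,\qquad Dv|_{s=0,1}=0,\qquad Pv=0,\qquad \int_\T\bar b\,dx=0 .\]
  It satisfies $\|v\|_\cX+|\tau|\le C\|G\|_0$.
\end{lem}

\begin{proof}
  With Neumann conditions, $L$ commutes with averaging in $t$ and with averaging
  in $s$. We treat $v-\bar v$ and $(\bar v,\tau)$ separately.

  \underline{The part $v-\bar v$.} It solves $L(v-\bar v)=G-\bar G$. Replace first
  $\rho^2$ by $1$. The $n$-th Fourier modes of the two components then solve
  equations of the form
  \begin{align}
    \label{eq:kappa}
    -D^2a+\kappa^2a=QG_n,\qquad \kappa^2=Q(in\mp\lambda)+\mu^2n^2 .
  \end{align}
  The neutral mode is absent. For all other modes $|\arg\kappa^2|\le3\pi/4$, since
  $\lambda\le1$. We may thus take $\operatorname{Re}\kappa\ge|\kappa|/3$. Moreover
  $|\kappa|$ is comparable to $K(n)$, with absolute constants if $n\ne0$. The
  Neumann solution is the convolution of $(2\kappa)^{-1}e^{-\kappa|Z|}$ with the
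  even periodic extension of $QG_n$. Hence
  \[\sup\big(|\kappa|^2|a|+|\kappa||Da|+|D^2a|\big)\le C\sup|G_n|\]
  with $C$ absolute, and we sum over $n$. The omitted term involves only the modes
  $n\neq0$ and satisfies
  $\|\mu^2\p_t((\rho^2-1)v_t)\|_0\le C\delta\|\mu^2v_{tt}\|_0$ with $C$ absolute.
  It is absorbed by a Neumann series.

  \underline{The part $(\bar v,\tau)$.} On functions of $t$ alone let
  \[T_\mu=(\p_t+1-Q^{-1}\mu^2\p_t\rho^2\p_t)^{-1}.\]
  The same Neumann series shows that $T_\mu:\cA_0\to\cA_2$ is uniformly bounded.
  The identity $T_\mu-T_0=Q^{-1}\mu^2(T_0\p_t)\rho^2(\p_tT_\mu)$ shows that
  $T_\mu-T_0$ has norm $O(\mu^2)$ on $\cA_0$. The averaged equation is
  \[\bar v-T_\mu(\bar v+\lambda J\bar v+\bc_1\bar b+\bc_2\tau)=T_\mu\bar G .\]
  For $\mu=0$ the left-hand side is a Fredholm operator of index zero from
  $\{\bar v\in\cA_0:\int\bar b\,dx=0\}\times\R$ to the $s$-independent functions in
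  $\cA_0$, because $T_0$ is compact there. It is injective by Proposition
  \ref{prop:model}(2). It is therefore invertible, and remains uniformly so for
  small $\mu$ and $Q\in[1,2]$. The equation then gives the bound in $\cA_2$.
\end{proof}

Lemmas \ref{lem:slave} and \ref{lem:linear} determine the constant $\delta_0$ of
Theorem \ref{thm:main}.

\subsection{The Nonlinear Problem}

We treat the neutral mode as an initial value problem in $Z$ with amplitude
$\alpha$, and use $Q$ to meet the boundary condition at the far wall. From now on
$\alpha>0$ is small and
\[h\le\alpha^2 .\]
Constants are independent of $\alpha$ until it is fixed at the end.

Let $\vartheta\in[0,1]$, $Q\in[1,2]$ and $A\in C[0,1]$ with
$\|A\|_\infty\le2\alpha$. Given $G\in\cA_0$, we set $\sigma=-Q\,PG$ and let $a$
solve
\begin{align}
  \label{eq:a}
  -D^2a+a=(1+k^2)A-\sigma,\qquad a=A\ \text{ at }s=0,1 .
\end{align}
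Let $(v^\sharp,\tau)$ be the solution from Lemma \ref{lem:linear} with right-hand
side $G-(PG)\be$, and put
\[v=(a-\bar a)\be+v^\sharp .\]
The maximum principle for \eqref{eq:a} and Lemma \ref{lem:linear} show that the
linear map $(A,G)\mapsto(v,\tau)$ is uniformly bounded into $\cX\times\R$. Since
$\cN$ is small, $G\mapsto\vartheta\cN(v,\tau)$ is a contraction on
$\{\|G\|_0\le\alpha\}$. Its fixed point depends continuously on
$(A,Q,\vartheta)$ and satisfies
\begin{align}
  \label{eq:sizes}
  \|G\|_0+\|\sigma\|_\infty+\|v^\sharp\|_\cX+|\tau|\le C\alpha^2,\qquad
  \|v\|_\cX\le C\alpha .
\end{align}
With this $\sigma$ we define $\hat A$ by
\begin{align}
  \label{eq:ivp}
  D^2\hat A+k^2\hat A=\sigma,\qquad \hat A(0)=\alpha,\qquad D\hat A(0)=0 .
\end{align}
If $\hat A=A$, then $a=A$ by uniqueness in \eqref{eq:a}, and consequently
\begin{align}
  \label{eq:fixed}
  \cL(v,\tau)=\vartheta\cN(v,\tau)+\lambda\bar A\,\be .
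\end{align}

The bound $\sigma=O(\alpha^2)$ controls \eqref{eq:ivp} only on intervals of length
about $1/\alpha$, while ours has length $1/\eps$. The next lemma supplies the
missing cancellation.

\begin{lem}[Reflection]
  \label{lem:reflect}
  There is $\beta>0$ such that the following holds for small $\alpha$. Suppose
  that $\hat A=A$ and $DA(Z_0)=0$, and that $d=\min(Z_0,\eps^{-1}-Z_0)\ge1$. Then
  for $0\le\zeta\le d$,
  \begin{multline*}
    |A(Z_0+\zeta)-A(Z_0-\zeta)|+|DA(Z_0+\zeta)+DA(Z_0-\zeta)|\\
    \le Ce^{\beta\zeta}\big(\mu+\alpha^2e^{-\beta d}\big).
  \end{multline*}
\end{lem}

\begin{proof}
  Let $\kappa$ be as in \eqref{eq:kappa} with $\mu=0$. Choose $\beta>0$ with
  $2\beta\le\operatorname{Re}\kappa$ for all $Q$ and all modes other than the
  neutral one. On $I=[Z_0-d,Z_0+d]$ write $v^*(Z)=v(2Z_0-Z)$ and $z=v-v^*$. Set
  \begin{align*}
    [a]_\beta=\sum_n\sup_{Z\in I}e^{-\beta|Z-Z_0|}|a_n(Z)|,\qquad
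    \mathcal D=[z]_\beta+[Dz]_\beta+[D^2z]_\beta .
  \end{align*}
  Note that $[aa']_\beta\le[a][a']_\beta$.

  By \eqref{eq:fixed}, \eqref{eq:rev} and $[(L-L_0)v]\le C\mu^2$, the function
  $L_0v$ equals $\vartheta\Phi(x,\bp,v,Dv,D^2v)$, plus a term independent of $Z$,
  plus an error $O(\mu)$ in $[\,\cdot\,]$. Since $\Phi$ is even in $Dv$, the same
  equation holds for $v^*$ with $\bp^*$ in place of $\bp$. From $[D\bp]\le C\mu$ we
  get $[\bp-\bp^*]_\beta\le C\mu$. By \eqref{eq:sizes}, the derivatives of $\Phi$
  in its last three arguments are $O(\alpha)$ in $[\,\cdot\,]$ on the segment
  joining the two sets of arguments. Subtracting the two equations, we find that
  $S=L_0z$ satisfies
  \begin{align}
    \label{eq:S}
    [S]_\beta\le C\alpha\mathcal D+C\mu .
  \end{align}

  We now estimate each mode of $z$. Since $Pv^\sharp=0$, the neutral mode of $z$
  is $A-A^*$. It vanishes at $Z_0$ together with its derivative. By variation of
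  constants for $D^2+k^2$, it contributes at most $C[S]_\beta$ to $\mathcal D$.

  Any other mode $z_n$ of either component is odd about $Z_0$ and solves
  $-D^2z_n+\kappa^2z_n=QS_n$. Hence
  \begin{align*}
    z_n=z_n^0+c_n\frac{\sinh(\kappa(Z-Z_0))}{\sinh(\kappa d)},\qquad
    z_n^0(Z)=\frac Q{2\kappa}\int_Ie^{-\kappa|Z-Z'|}S_n(Z')\,dZ' ,
  \end{align*}
  where $c_n=(z_n-z_n^0)(Z_0+d)$. Let $s_n=\sup_Ie^{-\beta|Z-Z_0|}|S_n|$. For
  $j\le2$ we have
  \begin{align*}
    |D^jz_n^0|\le C|\kappa|^{j-2}e^{\beta|Z-Z_0|}s_n,\qquad
    |c_n|\le2\sup|v_n^\sharp|+C|\kappa|^{-2}e^{\beta d}s_n .
  \end{align*}
  Since $d\ge1$ and $\operatorname{Re}\kappa\ge2\beta$, the $j$-th derivative of
  the quotient of hyperbolic sines is at most
  $C|\kappa|^je^{-\beta(d-|Z-Z_0|)}$. We sum over $n$ and use
  $\sum_n|\kappa|^2\sup|v_n^\sharp|\le C\alpha^2$. This gives
  \[\mathcal D\le C[S]_\beta+C\alpha^2e^{-\beta d}.\]
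  For small $\alpha$, \eqref{eq:S} now yields
  $\mathcal D\le C(\mu+\alpha^2e^{-\beta d})$. The neutral mode of this estimate is
  the claim.
\end{proof}

\begin{prop}
  \label{prop:amplitude}
  If $\alpha$ is small and $\hat A=A$, then the amplitude
  $m=(A^2+k^{-2}(DA)^2)^{1/2}$ satisfies $|m-\alpha|\le C\alpha^2$ on
  $[0,1/\eps]$.
\end{prop}

\begin{proof}
  As long as $m>0$, write $A=m\cos\Theta$ and $DA=-km\sin\Theta$ with
  $\Theta(0)=0$. Then
  \begin{align}
    \label{eq:polar}
    Dm=-\frac{\sigma\sin\Theta}k=O(\alpha^2),\qquad
    D\Theta=k-\frac{\sigma A}{km^2}.
  \end{align}
  Let $[0,Z^*]$ be the largest interval on which $m\ge\alpha/2$, and let
  $l=1+2\pi/k$. On $[0,\min(Z^*+l,1/\eps)]$ we have $m\ge\alpha/4$, and hence
  $D\Theta=k+O(\alpha)$. Let $0=Z_0<Z_1<\dots<Z_N$ be the points of $[0,Z^*]$ with
  $\Theta(Z_j)=j\pi$. They are critical points of $A$, and their spacing is
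  $\pi/k+O(\alpha)$. Put
  \[d_j=\min(Z_j,\eps^{-1}-Z_j),\qquad e_j=\mu+\alpha^2e^{-\beta d_j}.\]
  We claim that
  \begin{align}
    \label{eq:step}
    |m(Z_{j+1})-m(Z_{j-1})|\le Ce_j,\qquad 1\le j<N .
  \end{align}
  If $d_j<l$, this follows from $Dm=O(\alpha^2)$. Otherwise let
  $Z'=2Z_j-Z_{j-1}$, so that $Z'=Z_{j+1}+O(\alpha)$. Lemma \ref{lem:reflect},
  applied at $Z_j$, gives
  \[|m(Z')-m(Z_{j-1})|+|DA(Z')|\le Ce_j .\]
  Therefore $|Z'-Z_{j+1}|\le C|\sin\Theta(Z')|\le Ce_j/\alpha$. By
  \eqref{eq:polar}, $|m(Z')-m(Z_{j+1})|\le C\alpha e_j$, which proves
  \eqref{eq:step}.

  Since $N\le C/\eps$ and $\mu/\eps=h\le\alpha^2$, we have
  $\sum_je_j\le C\alpha^2$. Summing \eqref{eq:step} over odd $j$ gives
  $|m(Z_j)-\alpha|\le C\alpha^2$ for all even $j$. Every point of $[0,Z^*]$ lies
  within distance $2l$ of such a point, so the same bound holds on $[0,Z^*]$. For
  small $\alpha$ this forces $Z^*=1/\eps$.
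\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  \underline{Existence.} For $(A,Q,\vartheta)$ as above, let
  $\hat m^2=\hat A^2+k^{-2}(D\hat A)^2$ and
  \begin{align*}
    \hat\Theta=\int_0^{1/\eps}
    \Big(k-\frac{\sigma\hat A}{k\max(\hat m^2,\alpha^2/4)}\Big)\,dZ .
  \end{align*}
  By \eqref{eq:sizes}, $|\eps\hat\Theta-k(Q)|\le C\alpha$. Choose an integer $j$
  such that $\eps j\pi$ is within $\eps\pi$ of $(k(1)+k(2))/2$. Recall that
  $k(1)>k(2)$. If $\alpha$ and $\eps$ are small, it follows that
  \begin{align}
    \label{eq:sign}
    j\pi-\hat\Theta<0\ \text{ if }Q=1,\qquad j\pi-\hat\Theta>0\ \text{ if }Q=2 .
  \end{align}
  On the closure of
  $\mathcal O=\{\|A\|_\infty<2\alpha\}\times(1,2)\subset C[0,1]\times\R$ consider
  \[\mathcal F_\vartheta(A,Q)=(A-\hat A,\ j\pi-\hat\Theta).\]
  For fixed $\eps$ the functions $\hat A$ form a bounded set in $C^2[0,1]$. Hence
  $\mathcal F_\vartheta$ is a homotopy of compact perturbations of the identity.
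  It has no zero on $\p\mathcal O$. Indeed, Proposition \ref{prop:amplitude}
  excludes $\|A\|_\infty=2\alpha$, and \eqref{eq:sign} excludes $Q\in\{1,2\}$.

  For $\vartheta=0$ we have $\sigma=0$ and
  \[\mathcal F_0(A,Q)=\big(A-\alpha\cos(k(Q)Z),\ j\pi-k(Q)/\eps\big).\]
  The cosine term can be deformed linearly to zero without creating zeros on
  $\p\mathcal O$. By \eqref{eq:sign} the Leray-Schauder degree of $\mathcal F_0$ is
  thus one. Therefore $\mathcal F_1$ has a zero $(A,Q)$.

  At this zero $m\ge\alpha/2$, so \eqref{eq:polar} gives
  $\Theta(1/\eps)=\hat\Theta=j\pi$. Thus $DA$ vanishes at both ends. Integrating
  \eqref{eq:ivp} and using $\bar\sigma=0$, we get $\bar A=0$. By \eqref{eq:fixed},
  $v=A\be+v^\sharp$ solves \eqref{eq:reduced}. Proposition \ref{prop:reduce} and
  Lemma \ref{lem:equiv} now provide a smooth solution $u$ of \eqref{eq:NS} with
  force $\gamma\delta f$ and viscosity $\nu=\eps^2h^2$.

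  \underline{Upper bounds.} By \eqref{eq:u}, the components of $u$ are analytic
  functions of $x,Y,Y_x,\varpi,\tilde v$. These quantities and their derivatives
  with respect to $x$ and $Z$ are uniformly bounded. With \eqref{eq:grad} we obtain
  $|u|+\mu|\nabla u|\le C$. This gives (1) and the upper bound in (2).

  \underline{Lower bounds.} We have $D=\mu(1+\eta_s)\p_y$ with
  $|\eta_s|\le C\alpha$. Since $H=p+|u|^2/2$, $\Gamma=ru\cdot e_\theta$ and
  $|Dp|\le C\mu$, it follows that
  \[|D\tilde v|\le C(|DH|+|D\Gamma|)\le C\mu(1+|\nabla u|).\]
  On the other hand, $D\tilde v=-km\sin\Theta\,\be+O(\alpha^2)$ pointwise, by
  \eqref{eq:sizes} and $\mu\le\alpha^2$. For small $\alpha$ we conclude that
  \begin{align*}
    \nu|\nabla u|^2\ge c\alpha^2\qquad\text{on the set }\{|\sin\Theta|\ge\tfrac12\}.
  \end{align*}
  The derivative $\p_y\Theta$ lies between two positive constant multiples of
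  $1/\mu$. This set therefore occupies a fixed fraction of every segment of length
  at least $C\mu$ in the direction $e_y$. The segments crossing the shell have
  length $h=\mu/\eps$, so for small $\eps$ Fubini's theorem gives the lower bound
  in (2). Applying the same observation to the open intervals that make up the
  sections of $O$, and using Fatou's lemma, gives (3).

  Finally we fix $\alpha$ and set $h_0=\alpha^2$. The only condition on the
  viscosity was that $\eps=\sqrt\nu/h$ be smaller than a constant. The scaling
  noted after \eqref{eq:phi} removes the factor $\gamma\delta$ from the force and
  changes only the constants.
\end{proof}

\end{document}
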